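\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\add{\mathrel{+}=}

\begin{document}

\title[Historic behaviour of almost every orbit]
{Open sets of flows with historic behaviour of almost every orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On every closed manifold of sufficiently high dimension we construct an open set of smooth vector fields whose time averages diverge at Lebesgue almost every point. This answers Takens' last problem for flows in its strongest form. The proof uses a return map which simulates itself at smaller scales and cancels the effect of any small perturbation. It has a persistent historic wandering domain. A volume estimate across all scales shows that almost every orbit ends in such a domain.
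\end{abstract}

\section{Introduction}
\subsection{Main result}
Let $\phi^t$ be a flow on a closed manifold $M$. A point $x$ has \emph{historic behaviour} if the measures $\frac1T\int_0^T\delta_{\phi^t(x)}\,dt$ do not converge as $T\to\infty$. A measure is \emph{physical} if it is their limit for a set of points of positive volume. For a return map $\Phi$, a non-empty connected open set $W$ is a \emph{contracting non-trivial wandering domain} if
\begin{itemize}
\item the sets $\Phi^j(W)$, $j\ge0$, are disjoint and their diameters tend to zero;
\item they do not converge to a periodic orbit.
\end{itemize}

Bowen's attracting saddle cycle \cite{T94} has an open set of historic points, but a small perturbation breaks it. Ruelle \cite{R} and Takens \cite{T08} asked whether historic behaviour on a set of positive volume can be persistent. Palis \cite{P} conjectured that, for a dense set of systems, almost every orbit is described by one of finitely many physical measures.

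Wandering domains have been the main approach to Takens' problem. After an example of Colli and Vargas \cite{CV}, Kiriki and Soma \cite{KS} found historic wandering domains for a dense subset of the Newhouse domain. Berger and Biebler \cite{BB} treated the $C^\infty$ and analytic cases. Kiriki, Nakano and Soma \cite{KNS} obtained wandering domains near heterodimensional cycles, and Barrientos \cite{Ba} obtained historic ones there. See \cite{LR} for flows and \cite{Be} for a survey. These theorems concern dense sets of systems and a part of the phase space. Divergence almost everywhere is known for special systems or within special classes \cite{HK,Ta,CYZ,AG,CL}. One is led to the following form of the problem.

\begin{question}
Is there an open set of smooth systems on a closed manifold for which almost every point has historic behaviour?
\end{question}

For flows the answer is yes.

\begin{theorem}\label{main}
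There are integers $n_0$ and $r_0$ such that every closed connected manifold $M$ of dimension at least $n_0$ carries a $C^\infty$ vector field with a $C^{r_0}$ neighbourhood $\mathscr Z$ of the following kind. For every vector field in $\mathscr Z$, the historic points contain an open set of full volume in $M$. Every orbit in this set meets a contracting non-trivial wandering domain of a return map.
\end{theorem}

\begin{corollary}
No element of $\mathscr Z$ has a physical measure. Hence, for $r_0\le r\le\infty$, vector fields with a physical measure are not $C^r$ dense on $M$.
\end{corollary}

The numbers $n_0$ and $r_0$ are large and we do not estimate them. The last step uses a singularity of the flow, and we do not prove the analogous statement for diffeomorphisms.

\subsection{Outline of the paper}
In Section \ref{s2} we describe piecewise smooth maps, called systems, which execute the instructions of a counter machine. The proof then has four steps.
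\begin{description}
\item[step 1] We find compositions of maps in which arbitrary errors cancel to first order, up to a change of coordinates (Section \ref{s3}).
\item[step 2] We construct two machines which simulate each other at a smaller scale. This gives classes $\mathscr A$, $\mathscr B$ of systems and a renormalization with
$$\mathcal R(\mathscr A)\subset\mathscr B,\qquad \mathcal R(\mathscr B)\subset\mathscr A.$$
An open trap at each scale is carried into the trap at the next one (Section \ref{s4}).
\item[step 3] We show that almost every orbit of a system is trapped or leaves the system. The reason is that each failure of a simulation is accompanied by a large expansion of volume (Section \ref{s5}).
\item[step 4] We realize a system by a flow which sends all leaving orbits to the trap, and show that trapped orbits are historic (Section \ref{s6}).
\end{description}
Cancelling an error by repeating it in different frames is the principle of dynamical decoupling \cite{VK,KV}. Obtaining robustness by self-simulation is due to G\'acs \cite{G}; see also \cite{DRS}. The flow in step 4 is modelled on the geometric Lorenz flow \cite{GW}.

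We choose large integers in this order: $k$ and $E$; then even $K,m\ge 2E$; then $Q$; and finally $\ell$. The letter $C$ denotes constants independent of all of them. Constants in $O(\cdot)$ may depend on all of them except $\ell$. Put $r=m+1$, $\mu=2^{-\ell}$ and
\begin{gather*}
\lambda=\mu^{30},\quad \tau=\mu^{24},\quad t=\mu^{200},\\
s_0=\mu^{18},\quad s_1=\mu^{8},\quad (b_0,b_1,b_2)=(\mu^{20},\mu^{16},\mu^{14}).
\end{gather*}

\section{Machines and systems}\label{s2}
The coordinates of $\R^d$ are divided into ten \emph{work coordinates} $x_1,\dots,x_{10}$, two groups of $k$ \emph{ballast coordinates}, and $C$ \emph{counters}. A \emph{lattice point} has integer counters and all other coordinates zero. The \emph{deviation} of a point is its difference from the nearest lattice point. We write $x_i\add h$ for the map which adds $h$ to $x_i$.

An \emph{instruction} is one of the following:
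\begin{itemize}
\item[(I1)] the identity, $x_1\mapsto2^{\pm1}x_1$, $x_1\mapsto Q^{\pm1}x_1$, $x_2\add\pm x_1$, or an \emph{exchange} $(x_1,x_i)\mapsto\pm(x_i,-x_1)$;
\item[(I2)] $x_1\add\pm\tau$, or the addition of $\pm1$ or $\pm\ell$ to a counter;
\item[(I3)] $(x_1,x_2)\mapsto(x_1,x_2)/(1\pm\lambda x_1)$, or $x_1\mapsto x_1/(1\pm\lambda x_1)$;
\item[(I4)] a \emph{switch} by $\pm1$;
\item[(I5)] a \emph{test} of a counter at scale $s=1$, or of $x_1$ at scale $s\in\{s_0,s_1\}$.
\end{itemize}
Switches and tests act on $\R^d$ as the identity.

A \emph{machine} is a finite directed graph. Each vertex is either halting, with no outgoing edge, or carries an instruction. A test has a \emph{zero edge} and a \emph{non-zero edge}, and other instructions have one outgoing edge. At most two edges enter a vertex, and they have different \emph{colours} in $\{0,1\}$. We always use three copies of the graph, called \emph{sheets} and indexed by $\Z/3$. A switch changes the sheet by $\pm1$, and other edges preserve it. The map of the instruction executed along an edge $e$ is denoted by $g_e$.

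A coordinate is \emph{wide} for $e$ if it is a counter not exchanged by $g_e$, and \emph{narrow} otherwise. Put $h_i=\mu^{-2}$ for wide coordinates and $h_i=\mu^7$ for narrow ones, except that $h_i=s\mu^4$ for a coordinate tested at scale $s$. The \emph{core} $C_e$ is given by $|x_i|\le h_i$. On a non-zero edge the range of the tested coordinate is instead $[1/2,\mu^{-2}]$ for a counter and $[s/2,2s]$ for $x_1$. We use the norm
$$\|X\|=\max_{|\alpha|\le r}\ \sup_{C_e}\ h^\alpha|\partial^\alpha X|.$$
The \emph{box} $B_e$ is given by $|x_i|\le K\mu^{-3}$ for wide coordinates and $|x_i|\le K\mu^6$ for narrow ones. A tested coordinate must also satisfy $|x_i|\le Ks\mu^3$ on the zero edge and $|x_i|\ge s\mu/K$ on the other.

A \emph{system} assigns to each edge $e$, on each sheet, a closed set $D_e$ with $C_e\subset D_e\subset B_e$ and an injective $C^r$ map $F_e:D_e\to\R^d$, subject to two conditions.
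\begin{itemize}
\item[(S1)] $\|F_e-g_e\|\le\mu^{0.9E}$.
\item[(S2)] For $x\in D_e$ there are $p_1,p_2\ge0$ with $p=p_1+p_2\le\log(1/\mu)$ such that
$$|F_e(x)-g_e(\tilde x)|\le\mu^{E/2},\qquad \log|\det DF_e(x)|\ge\log\det Dg_e(x)+kp-\mu^{E/2}.$$
Here $\tilde x$ is obtained from $x$ by multiplying the two ballast groups by $e^{p_1}$ and $e^{p_2}$.
\end{itemize}
We call $p$ the \emph{penalty}. A \emph{path} of the system is a sequence of consecutive edges $e_i$ together with points $x^{(i)}\in D_{e_i}$ such that $x^{(i+1)}=F_{e_i}(x^{(i)})$. Its Jacobian is denoted by $J$. An \emph{exit point} is a point at a non-halting vertex which lies in the domain of no outgoing edge.

\section{Cancellation of errors}\label{s3}
In this section $\tau$ is a variable. The \emph{gates} are the linear maps (I1), the maps
\begin{gather*}
T:\ x_1\add\tau,\qquad a:\ x_1\mapsto\tau x_1,\\
N:\ x_2\mapsto x_2(1+x_1),\qquad P:\ (x_1,x_2)\mapsto(x_1,x_2)/(1+x_1),
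\end{gather*}
and their inverses. Let $G$ be the group generated by the gates other than $a^{\pm1}$. It contains the translations $T_i:x_i\add\tau$. It also contains the shear $S:x_2\add\tau x_1$, because
\begin{equation}\label{rel}
NT_2=T_2SN,\qquad PT_2=T_2S^{-1}P.
\end{equation}
A map has \emph{depth} at most $D$ if it is a product of elements of $G$ and at most $D$ factors $a$.

Consider a set of \emph{nodes} with three kinds of \emph{letters}. All gates are available at each node and preserve the node. \emph{Moves} change the node and have inverse moves. \emph{Idle} letters preserve the node. Moves and idle letters act on $x$ as the identity.

Each letter $\omega$ at each node carries an arbitrary polynomial vector field $X_\omega$ of degree at most $m$. We regard it as an infinitesimal error made just before the letter, or just after it when $\omega=a^{-1}$. The \emph{error} of a word $\omega_1\dots\omega_L$ is
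$$\sum_i\varphi_i^*X_{\omega_i},\qquad \varphi^*X=(D\varphi)^{-1}X\circ\varphi,$$
where the \emph{frame} $\varphi_i$ is the composition of the maps preceding the $i$-th error. A \emph{loop} is a word which returns to its node and whose map is the identity. Its depth is the largest depth of its frames. Words will always be chosen independently of the fields $X_\omega$.

An expression linear in the $X_\omega$ is \emph{negligible} if it is $\tau^{-C}$ times a holomorphic function of $(x,\tau)$ vanishing to order $m$ at the origin. Equalities in this section are meant modulo negligible terms.

Deform the gates by replacing $\tau$ with $(1+c)\tau$ in $a$, and $1+x_1$ with $1+(1+c)x_1$ in $N$ and $P$. Let $Z_g$ be the error given by the derivative of this family at $c=0$. It is zero unless $g$ is one of $a^{\pm1},N^{\pm1},P^{\pm1}$.

\begin{proposition}\label{correct}
For a suitable $Q$ the following holds. Each node $s$ has a polynomial field $\eta_s$ and a number $c_s$, linear in the errors of the gates at $s$ with coefficients in $\tau^{-C}\Q[\tau]$. Each gate or move $g$ from $s$ to $s'$ can be preceded by a loop of depth at most $C$ so that the resulting word has error
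$$g^*\eta_{s'}-\eta_s+c_sZ_g.$$
For $g=a^{-1}$ the loop follows $g$, and the equality is read in the coordinates after $g$.
\end{proposition}

The first difficulty is that a word can only add errors.

\begin{lemma}\label{cone}
Let $\mathcal U=G\cup GaG$. The following hold for operators on vector fields.
\begin{enumerate}
\item There is a finite relation $n_*+\sum_{u\in\mathcal U}n_uu^*=0$ with integers $n_*>0$, $n_u\ge0$.
\item Multiplication by $\tau^{-1}$, and every rational linear operator changing degrees in $x$ by at most one, are rational combinations of pull-backs of depth at most $C$.
\item If $Q$ is sufficiently divisible, multiplication by $Q^{-1}$ is an integer combination of such pull-backs.
\end{enumerate}
The combinations in {\rm(1)} and {\rm(2)} do not involve $Q$.
\end{lemma}

\begin{proof}
Omit the gates $Q^{\pm1}$ for the moment. Filter fields by their total degree in $(x,\tau)$. The group $G$ preserves this filtration, and $a^*$ lowers the degree by at most one. So $u^*$, $u\in\mathcal U$, maps fields over $\Q[\tau]$ modulo degree $>m$ to fields over $\tau^{-1}\Q[\tau]$ modulo degree $\ge m$. These operators span a finite-dimensional space $\mathcal W$.

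Put $\pi X=X_1(0,0,x_3,\dots,x_d)\partial_1$. For $b=\operatorname{diag}(\frac14,\frac12,1,\dots,1)$ we have $4^{-n}(b^n)^*\to\pi$, and $\pi$ is a rational polynomial in $b^*$. Changing the signs of $x_1$ and $x_2$ turns $\pi$ into $-\pi$. Hence the closed convex cone generated by the $u^*$ contains the linear span $\mathcal J$ of the operators $u^*\pi h^*$, $u\in\mathcal U$, $h\in G$. We show that $\mathcal J=\mathcal W$.

The space $\mathcal J$ is stable under $G$ on both sides. It is stable under multiplication by $\tau$, since $(S^*-1)(f\partial_1)=-\tau f\partial_2$ for $f=f(x_3,\dots,x_d)$.

Homogeneous fields of degree $j$ in $x$ split into the divergence-free fields $V_j^0$ and the multiples $V_j^1$ of the Euler field. The non-zero spaces among these are pairwise non-isomorphic absolutely irreducible $GL_d$-modules. The linear gates generate a Zariski dense subgroup of $GL_d$. Its group algebra therefore acts as the direct sum of the endomorphism algebras of these modules. The ideal generated by $\pi$ is $\bigoplus\operatorname{End}V_j^0$, so this sum lies in $\mathcal J$.

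Since $\log T^*=\tau\,\partial/\partial x_1$, the operator $a^*\pi\log T^*$ sends $X$ to $\pi(\partial X/\partial x_1)$. For $j\ge1$ it maps both $V_j^0$ and $V_j^1$ non-trivially to $V_{j-1}^0$. In the other direction,
$$(N^*-1)(f\partial_1)=-fx_2(1+x_1)^{-1}\partial_2 .$$
For $f=x_3^{j-1}$ the leading term has non-zero components in both $V_j^0$ and $V_j^1$. Applying $(N^*-1)a^*\pi\log T^*\in\mathcal J$ to $x_3^{j-1}$ times the Euler field, we see that this operator has a non-zero block $V_j^1\to V_j^1$. Thus $\operatorname{End}V_j^1\subset\mathcal J$, and $1\in\mathcal J$.

Finally, $a^*=a^*\pi_{-1}+\sum_{l\ge0}\tau^l\pi_l$, where the $\pi_l$ are the weight projections for dilations of $x_1$. Since $\pi_{-1}\in\bigoplus\operatorname{End}V_j^0$, we get $a^*\in\mathcal J$. So $\mathcal J=\mathcal W$. A dense convex cone is the whole space, and all our operators are rational. This proves (1).

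The lowering and raising operators above give the operators in (2) by a bounded number of compositions. Next write $1=\sum A_i\pi B_i$, using $1\in\mathcal J$. Replacing $\pi$ by $a^*\pi$ gives $\tau^{-1}$. Using the dilation $x_1\mapsto Q^2x_1$ in place of $a$ gives $Q^{-2}$, with denominators independent of $Q$. This proves (3).
\end{proof}

Write $Y\equiv0$ if $Y$ is the error of a loop of depth at most $C$. Such errors can be added without increasing the depth.

\begin{lemma}\label{neg}
If $Y\equiv0$, then $-Y\equiv0$, and $u^*Y\equiv0$ for every $u$ of depth at most $C$.
\end{lemma}

\begin{proof}
Insert a loop with error $Y$ between a word for $u$ and its inverse word. The result has error $u^*Y+Y_u$, where $Y_u$ is the error obtained when nothing is inserted. By Lemma \ref{cone}(1) we obtain a loop with error $-Y+Y_*$, where $Y_*=\sum n_uY_u$. Now $Y_*$ is itself the error of a loop and does not depend on $Y$. Applying the construction to $Y+Y_*$ gives $-Y$. The second assertion follows by cancelling $Y_u$.
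\end{proof}

We call the loop with error $-Y$ the \emph{negation} of the given loop.

\begin{proof}[Proof of Proposition \ref{correct}]
We shall use finitely many operators from Lemma \ref{cone}(2), none of which depends on $Q$. Take $Q$ divisible by all their denominators. By Lemmas \ref{cone}(3) and \ref{neg}, they preserve the relation $\equiv$. They are applied at most $C$ times in succession, so depths stay bounded by $C$. Note also that two words with the same ends and the same map have congruent errors.

Let $e_i$ be the error of a fixed word for $T_i$. Write $\Delta_i=T_i^*-1=\tau U_i\partial_i$, where $U_i^{\pm1}$ are polynomials in $\Delta_i$. Since translations commute, $\Delta_ie_j\equiv\Delta_je_i$. So $Y_i=\tau^{-1}U_i^{-1}e_i$ satisfies $\partial_iY_j\equiv\partial_jY_i$. Put
$$\eta_s=\int_0^1\sum_ix_iY_i(ux)\,du+\text{const}.$$
The homotopy formula gives $\Delta_i\eta_s\equiv e_i$. Subtract $g^*\eta_{s'}-\eta_s$ from the error of each letter $g$, and call the result $e_g$. This does not change the errors of loops, and the translations now have error $\equiv0$.

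Let $g$ be a move or a word for an integer linear map. The relations between $g$ and the translations give $\Delta_ie_g\equiv0$, so $e_g\equiv e_g(0)$. Choose the constant in $\eta_s$ so that $e_g(0)=0$ for a fixed word for $2\,\mathrm{Id}$. Commutation with $2\,\mathrm{Id}$ then gives $e_g\equiv0$ for all these $g$, and hence for their inverses.

The gate $a$ commutes with $T_i$ for $i\ge2$ and with $\operatorname{diag}(1,2,\dots,2)$. So $e_a\equiv\alpha(x_1)\partial_1$. It also commutes with the doubling of $x_1$, so $e_a\equiv c_sx_1\partial_1$ for some $c_s$. Subtract $c_sZ_g$ from all errors. The relations used below hold for the deformed gates too, so they still give congruences.

Let $g=N$ or $P$. In \eqref{rel} write $S=a^{-1}\circ(x_2\add x_1)\circ a$. We obtain $\Delta_2e_g\equiv0$. Moreover $g$ commutes with $T_i$ for $i\ge3$ and with $\operatorname{diag}(1,2,\dots,2)$, so again $e_g\equiv\alpha(x_1)\partial_1$. Since $N$ commutes with $x_3\add x_1$ and $P$ commutes with $x_2\add x_1$, we get $e_g\equiv0$.

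Thus every remaining error can be cancelled by a loop.
\end{proof}

Errors will also depend polynomially on the position of a letter in its word. We remove this dependence with a variant of Prouhet's theorem on equal power sums.

\begin{lemma}\label{prouhet}
Given $\theta_1,\dots,\theta_L\in\Q$, there are disjoint finite sets $\Theta_1,\dots,\Theta_L$ of equal size, consisting of arbitrarily large rationals, such that $\theta_i^j+\sum_{\theta\in\Theta_i}\theta^j$ is independent of $i$ for each $j\le m$.
\end{lemma}

\begin{proof}
Consider tuples of disjoint sets of equal size whose power sums agree in degrees below $j$. Their $j$-th power sums define a \emph{defect} in $\Q^L/\Q(1,\dots,1)$, which is invariant under a common translation. Defects can be added, permuted and multiplied by $j$-th powers of rationals. So they form a subspace invariant under permutations. By irreducibility it is the whole space once it is non-zero.

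It is non-zero for $j=1$. Given tuples with $j$-th defects $\pm c\neq0$, unite one with a translate of the other. The $(j+1)$-th defect of the union is a non-constant function of the translation. So all defects occur for every $j$, and we can correct the degrees $1,\dots,m$ in turn.
\end{proof}

\section{Self-simulation and renormalization}\label{s4}
\subsection{The program}
We first describe a program which simulates a machine with numbered vertices. It acts on a point $x\in\R^d$, which will later be the deviation, and on a node. A node consists of a sheet and the values of some \emph{program counters}. One of these, $\nu$, holds the number of the simulated vertex. The program uses the gates and the following commands.
\begin{itemize}
\item Moves: add $\pm1$, $\pm\ell$ or $\pm2^\ell$ to a program counter; switch; or move $\nu$ along an edge with prescribed test outcome and colour. The colour makes the last move invertible.
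\item Idle commands: merge two lines, or branch according to the vanishing of a counter, the instruction at $\nu$, or the colour of an outgoing edge.
\item \emph{Assertions}, which halt unless all program counters are in their intended ranges and $\nu$ is a non-halting vertex.
\item The \emph{decision}, which branches according to whether $x_1$ is near $0$ or near $s_0$.
\item \emph{Checks} of rank $j=0,1,2$, which do nothing if $|x|$ is much smaller than $b_j$.
\end{itemize}
Every iteration of a repetition starts with an assertion. In a \emph{repetition of rank $j$} this is followed by a check of rank $j$. Up to $\mu^{-C}$ iterations are counted with $C$ nested counters of size $O(\mu^{-1})$. A \emph{scaling} consists of at most $C\ell$ halvings or doublings of one coordinate.

We use the following blocks. Auxiliary coordinates are work coordinates, and their contents are restored exactly.

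(B1) The gates $g=N^{\pm1},P^{\pm1}$ are used only in this form: scale $x_1$ by $\tau$, apply $aga^{-1}$ at a single node, and scale back. The result is $g$. The map $aga^{-1}$ does not depend on the deformation parameter $c$. The gates $a^{\pm1}$ occur nowhere else in the program.

(B2) A commutator of $N$ with a shear is $x_l\add x_ix_j$. Further commutators and scalings give $x_l\add cx_ix_j$, $cx_i^2$ and $cx_i$, and also $x_l\add c$ for $c\le\tau$. Here $c$ is a power of two. In these conjugations by scalings we always contract first.

(B3) Let $\psi(w)=w^2/(1+w^2)$, and let $\rho\ge\mu^{55}$ be a power of two. Scale two auxiliary coordinates $u,v$ by $t^3$, and add $t(x_i/\rho)^2$ to $u$. In a repetition of rank $2$, apply $1/t$ times the volume-preserving map
$$PN^3:\ (u,v)\mapsto\bigl(u/(1+u),\,v(1+u)^2\bigr).$$
Apply $x_l\add t^{-1}ux_j$, and undo the preceding operations. The result is $x_l\add\psi(x_i/\rho)x_j$, except that $t^2$ times the original content of $u$ is added to $(x_i/\rho)^2$. This term affects none of our estimates and is omitted from the notation.

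(B4) Commutators of these maps give $x_l\add c\chi$ and $x_l\add c\chi x_j$, where $\chi$ is any fixed integer polynomial in functions $\psi(x_i/\rho)$. Take the commutator of the first with $N$, after scaling $x_l$ by $t$. This multiplies a chosen coordinate, not involved in $\chi$, by $1+c\chi\cdot(1+O(t))$.

\smallskip
The main cycle begins at a place called the \emph{base}. Put $y=x/\lambda$. After an assertion and a check of rank $0$, the program reads the instruction at $\nu$ and does three things.

\emph{The penalty.} To each coordinate assign the \emph{source} $\psi(\mu^3y_i)^K$ if it is wide for that instruction, and $\psi(y_i/\mu^6)^K$ if it is narrow. A coordinate tested at scale $s$ has the additional source
$$\psi\bigl(y_i/s\mu^3\bigr)^K\bigl(1-\psi(y_i/s\mu)\bigr)^K .$$
In a repetition of rank $1$ with $8\ell/t$ iterations, multiply the first ballast group by $1+t\chi\cdot(1+O(t))$ for each source $\chi$ of a coordinate outside this group. Then do the same to the second group, with the sources of the first.

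The resulting triangular map $\Pi$ multiplies the groups by factors $e^{p_1},e^{p_2}\ge1$ and has Jacobian $e^{kp}$, where $p=p_1+p_2$. Outside the boxes some source is at least $1/4$. Hence
\begin{equation}\label{pen}
p\le\mu^{K}\ \text{ on the cores},\qquad p>\log(1/\mu)\ \text{ outside the boxes}.
\end{equation}

\emph{The instruction.} The program applies the instruction to $y$. In terms of $x$ this is a linear gate, a translation, $P^{\pm1}$, $(PN)^{\pm1}$, or a switch. For a test put
$$\sigma=1-\bigl(1-\psi(y_i/s\mu^2)^K\bigr)^K .$$
On the two boxes $\sigma$ is $O(\mu^{2K})$-close to $0$ and to $1$ respectively. Add $s_0\sigma$ to an auxiliary coordinate, by scaling it by $\tau/s_0$, adding $\tau\sigma$ and scaling back. Apply the decision to this coordinate, after an exchange, and then undo the addition.

\emph{The update.} The program reads the colour of the selected edge, moves $\nu$ along it and returns to the base.

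\smallskip
The main cycle is preceded by a \emph{prelude}, during which $\nu=0$. It is a repetition of rank $0$ followed by one switch. Its iterations, called \emph{stages}, are indexed by $i=0,\dots,30\ell+1$. Put $\rho_i=2^{-i}\tau$. Stage $i$ divides $x$ by $4$. It then applies to each coordinate, in units of $\rho_i$, an approximation of the time-$T_0$ map $\gamma$ of $\dot w=\varphi(w)=w\psi(w)^K$. The integer $T_0$ is chosen so that $\gamma(\frac14)\in[\frac13,\frac25]$.

The approximation is a repetition of rank $1$ with $T_0/t^2$ iterations. One iteration is the commutator of $u\add t\varphi(w)$ and $w\add tu$, followed by multiplication of $u$ by $1+t^2\varphi'(w)(1+O(t))$. This is available by (B4), since $\varphi'=\psi^K(1+2K(1-\psi))$. In the coordinates $x$ it differs from the Euler step of length $t^2$ by $O(t^2\mu^{60})$ in $C^1$.

We have $\varphi'\ge0$, and $\varphi'(w)\ge\varphi'(w_0)$ if $|w|\ge w_0$ and $0\le w_0\le\frac25$. So $\gamma'\ge1$ everywhere, and for $|w|\ge\frac14$,
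$$\gamma'(w)\ge\gamma'(\tfrac14)\ge\varphi(\tfrac13)/\varphi(\tfrac14)\ge1.7^K\ge4^{d+1}.$$
Thus, in the maximum norm, stage $i$ has this property:
\begin{equation}\label{stage}
\text{it maps }\{|x|<\rho_i\}\text{ into }\{|x|<0.9\rho_{i+1}\},\text{ and has Jacobian}\ge2\text{ elsewhere.}
\end{equation}

\subsection{Words and addresses}
Replace each gate and move of the program by its word from Proposition \ref{correct}. The other commands are replaced by loops with zero error, as follows.

Each outcome of a branching or an assertion is an idle letter, and is followed by its negation. Each entrance of a merge is an idle letter, and is preceded by its negation. The zero outcome of the decision is treated as a branching. For the other outcome take the loop
$$(x_1\add s_0),\quad \text{test},\quad (x_1\add-s_0),$$
followed by its negation, and rotate the word so that it starts with the test. The last two errors of this loop are expanded about $x_1=s_0$. Inside a word, an unintended outcome of any letter leads to a halt.

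For the check of rank $j$ we use letters $U^{\pm1}:x_1\add\pm s_1(x_2/b_j)^K$. For $|x|=O(\tau)$ they are the identity up to $O(\mu^K)$, and we count them as idle. The \emph{raw check} does the following for each coordinate in turn. It brings the coordinate to the place $x_2$ by exchanges, performs
$$\text{test},\quad U,\quad \text{test},\quad U^{-1},$$
and returns the coordinate to its place. Both tests are tests of $x_1$ at scale $s_1$ and must give zero. Before the raw check we put loops cancelling its error. By Lemma \ref{neg} we may cancel the tests separately from the rest. So in these loops $U$ is always followed at once by $U^{-1}$.

Give distinct positive \emph{addresses} to the letters of all these words. A branching or merging letter shared by several words has one address. For each word $w$ choose a loop $Z$ with zero error which contains the letters of $w$ in the same frames. If $w$ has zero error and is itself a loop, take $Z=w$. For a gate or move, close $w$ by the inverse letter and append the negation.

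Insert copies of $Z$ at the place of the correcting loop of $w$, and give them addresses by Lemma \ref{prouhet}. Here $\theta_i$ is the address of the corresponding letter of $w$, or $0$ if there is none. Finally multiply all addresses by a common denominator. Since the error of $Z$ vanishes identically, we obtain:
\begin{itemize}
\item[(W)] If the error of each letter is a polynomial of degree at most $m$ in its address, then the addressed word has the error that $w$ would have with all addresses equal to $0$.
\end{itemize}

\subsection{The two machines}
Each letter is performed by a subroutine. It changes the lattice point as the letter changes the node, and applies the map of the letter to the deviation.

The gate $a$ consists of $24\ell$ halvings. The maps $P$ and $PN$ consist of $1/\lambda$ instructions (I3), and this gives $N$. The translation by $s_0$ is a repetition of $T$. The map $U$ is obtained by the commutators of (B2), using only work coordinates. To exchange $x_1$ with the deviation of a counter, we empty the counter into a scratch counter, apply the exchange and restore the counter. Subroutines clear their scratch counters at the beginning and the end. Repetitions involving work coordinates verify the ranges of their own counters at each iteration. Entrances and exits are identity vertices.

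\emph{Machine $B$} has a separate copy of the appropriate subroutine for each address $\theta$. The copies are joined by edges of colour $0$. The $i$-th vertex of the library of subroutines has, in the copy $\theta$, the number $\theta n_1+i$, where $n_1$ is the size of the library.

\emph{Machine $A$} has just one copy of each subroutine, and keeps the address in a counter. Every exit leads to a part called the \emph{hub}. The hub counts the address down to zero along a chain of vertices, loads the next address and enters the next subroutine. It halts at an invalid address. Exchanges with the address counter are performed in the hub. Thus subroutines never test or exchange the address counter, and the hub never tests or exchanges any other counter.

Both machines have a start vertex numbered $0$, leading to the prelude, and a base vertex. Identity vertices are inserted so that at most two edges enter each vertex.

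We let the program in $A$ simulate $B$, and the program in $B$ simulate $A$. This is the usual self-reference, and it concerns only the subroutines which consult the simulated graph. In each of them leave a marked vertex, to be replaced by a chain adding $n$ to a scratch counter. Let $n$ be a G\"odel number of the pair of graphs \emph{before} this replacement. The instruction, neighbours and colours of the vertex $\nu$ \emph{after} the replacement are fixed primitive recursive functions of $(n,\nu)$. They are computed by fixed programs of nested count-down loops \cite{MR}, which we put after the marked vertex.

So the number of counters and the nesting depth of all repetitions are at most $C$. The graphs do not depend on $\ell$, and in the intended runs all counters are $O(\mu^{-1})$.

One passage through the main cycle, simulating an edge $e$, follows a sequence of edges determined by $e$. We call it the \emph{macro} of $e$. Its length lies between $\ell$ and $\mu^{-C}$.

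\subsection{Renormalization}
Let $\mathscr A$ be the class of systems on $A$ with $\|F_e-g_e\|\le\mu^E$. Let $\mathscr B$ be the class of systems on $B$ such that, for an edge $e$ from $\nu$ to $\nu'$,
\begin{equation}\label{struct}
\Bigl\|F_e-g_e-\sum_{j=0}^m\bigl(\nu^jX_j+\nu'^jX_j'\bigr)\Bigr\|\le\mu^{1.5E},\qquad \|X_j\|,\|X'_j\|\le\mu^{0.9E}.
\end{equation}
Here $X_j,X_j'$ may depend only on the instruction, outcome, colour and sheet of $e$.

\begin{proposition}\label{ren}
Let $F$ belong to $\mathscr A$ or $\mathscr B$. There is a system $F'=\mathcal RF$ in the other class, together with a chart
$$H_v(y)=z_v+\lambda y+\eta_v(\lambda y),\qquad |y|\le\mu^{-4},$$
at the base of $F$ for each vertex $v$ of the other machine. Here $z_v$ is the lattice point recording $v$, and $\eta_v$ is $\mu^{0.8E}$-small in $C^1$. For an edge $e$ from $v$ to $v'$ and $y\in D'_e$, the $F$-orbit of $H_v(y)$ stays in the cores, follows the macro of $e$ and arrives at $H_{v'}(F'_e(y))$. On $C_e$, every intermediate point is a $\mu$-Lipschitz function of $y$.
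\end{proposition}

\begin{proof}
\textbf{Step 1: the exact orbit.}
Let $\xi_i(y)$ be the orbit of $z_v+\lambda y$ along the macro of $e$, under the exact maps $g_i$. It is holomorphic on the complex neighbourhood of $C_e$ with radii $h_j$. Indeed, there each argument of $\psi$ is either small or large and nearly real.

Frames vanish at $(x,\tau)=0$, and our conjugations contract first. So the deviation is $O(\tau)$, with two exceptions. Near the decision it may contain a constant of size $O(s_0)$. Inside $U^{\pm1}$ it may be amplified by $s_1/b_j$; we avoid this by performing the commutators first, with $x_l\add x_2$ as the initial shear, on a target scaled by $b_j/s_1$. Thus $\xi_i$ lies well inside the cores and varies by $O(\tau)$. Since all $h_j\ge\mu^{22}$, Cauchy's estimates give $|D\xi_i|=O(\mu^2)$.

At any moment at most $C$ scalings and $C$ factors $a$ are outstanding. Hence the derivatives of all partial compositions along $\xi_i$, and their inverses, have norm at most $\mu^{-C}$.

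\textbf{Step 2: the first-order term.}
Let $\varepsilon$ be $\mu^E$ for $\mathscr A$ and $\mu^{0.9E}$ for $\mathscr B$. Let $X_i$ be the Taylor polynomial of degree $m$ of $F_{e_i}-g_i$ at the nearby lattice point $z_i$. At the non-zero edge of the decision we centre $x_1$ at $s_0$ instead. In $A$ we make two more changes to $z_i$. On subroutine edges we replace the address by $0$, and on hub edges we replace all other counters by $0$.

The replaced counters have length scale $\mu^{-2}$ and values $O(\mu^{-1})$. So each coordinate of $\xi_i-z_i$ has norm $O(\mu)$ times its length scale. The same holds for any map $\mu^{100}$-close to $\xi_i$ in norm. The Taylor remainder composed with such a map therefore has norm $O(\mu^{m+1})$.

Induction on $i$ now shows that the true orbit is $\mu^{-C}\varepsilon$-close to $\xi_i$ in norm. At the end the difference is
\begin{equation}\label{first}
\sum_iD(g_L\circ\dots\circ g_{i+1})\,X_i(\xi_i)+O\bigl(\mu^{-C}(\varepsilon^2+\mu^m)\bigr).
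\end{equation}
No derivative is lost, because only the $g_i$ and the polynomials $X_i$ are expanded.

\textbf{Step 3: cancellation.}
Collect the terms of \eqref{first} belonging to one subroutine, and truncate again at degree $m$. This gives the error of the corresponding letter, in the sense of Section \ref{s3}. Its coefficients of degree $j$ are at most $\mu^{-C}\varepsilon h^{-j}$ with $h=\mu^{22}$. If $x_1$ is not tested and $U^{\pm1}$ is not used, we may take $h=\mu^7$. Apart from the decision, which has been recentred, only words of the latter kind meet a deviation of size $s_0$. So every word is evaluated at $|x|+\tau=O(\mu h)$, and negligible terms contribute at most $\mu^{m-C}$.

In $A$, the error of a letter at a given node is a polynomial in the address, by our choice of $z_i$. Exchanges performed in the hub are given error zero. In $B$ the same holds by \eqref{struct}, up to $\mu^{1.5E-C}$, because vertex numbers are affine in the address. For an edge joining two copies we assign the terms in $\nu'$ to the next letter. At the base, these terms are added to $\eta_v$.

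By (W) and Proposition \ref{correct}, the errors of the words telescope along the macro. The terms $c_sZ_g$ cancel by (B1). The two boundary terms are removed by the charts $H_v$ and $H_{v'}$. Define $F'_e$ to be the macro read in these charts. By \eqref{pen}, which also holds on the complex neighbourhood, $\Pi$ is the identity up to $\mu^{K-C}$ in norm.

If $F\in\mathscr B$, nothing else is left, and $\|F'_e-g_e\|\le\mu^{1.5E-C}\le\mu^E$.

If $F\in\mathscr A$, the terms of the hub are left. During these steps the counter $\nu$ holds the number of one end of $e$, and each term is a polynomial in this number. The frames, the hub edges and the other counters depend only on the instruction, outcome, colour and sheet of $e$. So \eqref{struct} holds, with coefficients of size $\mu^{E-C}$ and remainder $\mu^{2E-C}$.

\textbf{Step 4: the domains.}
Put $D'_e=\{y\in B_e:\ p(y)\le\log(1/\mu)\}$, with $p$ as in \eqref{pen}. For such $y$ the exact orbit still lies well inside the cores. Its partial maps and their inverses have first and second derivatives at most $\mu^{-C}$, because $\Pi$ is triangular. By (S1), $F'_e$ is $\mu^{0.8E}$-close to $g_e\circ\Pi$ in $C^1$. This gives (S2). Finally, $F'_e$ is injective because it is a composition of injective maps.
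\end{proof}

From now on $F\in\mathscr A$, and we call $\mathcal R^nF$ the system of \emph{level} $n$. Its \emph{trap} consists of the ball $\{|x|<\tau/2\}$ at the start vertex, together with the states just after the check of stage $i$ which have the intended counters and deviation less than $\rho_i$. By \eqref{stage}, an orbit in the trap stays in the cores and reaches the base with $\nu=0$ and deviation less than $\lambda\tau/4$. This point represents a point of the next trap. Hence the orbit is infinite and passes through the traps of all deeper levels.

\section{Orbits which avoid the traps}\label{s5}
Cut a path at its visits to the base, and call the parts \emph{pieces}. A piece from base to base is \emph{complete}. It is \emph{regular} if it starts at $H_v(y)$ with $y$ in some $D'_e$. A maximal sequence of consecutive regular pieces represents a path of the next level, which we call a \emph{derived} path. A path is \emph{free} if neither it nor any of its iterated derived paths meets a trap.

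\begin{proposition}\label{null}
At each level the following hold.
\begin{enumerate}
\item For every exit point, the sum of $1/J$ over all free paths ending there is at most $\mu^{-C}$.
\item The points with an infinite free orbit form a set of measure zero.
\end{enumerate}
\end{proposition}

Call a piece \emph{paid} if $J\ge\mu^{-k/2}$. It is essential below that $C$ does not depend on $k$.

\begin{lemma}\label{piece}
\begin{enumerate}
\item Pieces follow at most $\mu^{-C}$ different sequences of edges. Every portion of a free piece has $J\ge\mu^C$.
\item Suppose that a piece starts at some $H_v(y)$, and is complete or ends at an exit point. Then it is regular or paid, and $v$ is not halting.
\item A complete piece which is not paid ends at some $H_{v'}(y')$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: counting.}
A path may start with arbitrary counters of size $O(\mu^{-3})$. All repetitions are count-downs nested to depth $C$, so a piece has length at most $\mu^{-C}$.

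By (S2), a counter changes by integers and negligible amounts, except at exchanges. Before and after an exchange it is $O(\mu^5)$. So either it starts within $2K\mu^3$ of an integer, which then determines the outcomes of its tests, or it never tests as zero. The only other choice in a piece, apart from halting, is the decision. This gives the bound on the number of sequences.

The assertions ensure that, after its first subroutine, a piece follows the program with no repetition running longer than intended.

\textbf{Step 2: checks.}
For a portion of a piece, let $\Sigma$ be the sum of its penalties, and let $I$ be the sum of $\log\det Dg_e$ along it. By (S2),
\begin{equation}\label{jac}
\log J\ge I+k\Sigma-1.
\end{equation}

The word of a check of rank $j$ ends with the raw check. Penalties do not affect work coordinates. So, anywhere in the domains, $U$ adds $s_1(x_2/b_j)^K$ to $x_1$, with an error $O(\mu^{E/3}(1+|x_2/b_j|)^K)$. If both tests give zero, then $|x_2|\le b_j$. Afterwards this coordinate is only moved, perturbed negligibly, and multiplied by penalty factors. Hence
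\begin{equation}\label{chk}
\text{after a check of rank $j$ the deviation is at most }2b_je^{\Sigma},
\end{equation}
where $\Sigma$ refers to the check.

Suppose that the deviation is $O(b_j)$ after a check of rank $j\in\{1,2\}$. Then the rest of that iteration stays in the cores, including its inner checks. As in Step 4 of the previous proof, it follows the exact program within $\mu^{0.8E}$ in $C^1$. The same holds for a stage if the deviation after its check is $O(\mu^{19})$. From that deviation it also holds for the computation of $\Pi$, as long as the accumulated $p$ is at most $1+\log(1/\mu)$.

\textbf{Step 3: the Jacobian.}
Consider a portion of one stage or of one passage through the main cycle. Its linear instructions contribute at least $-C\ell$ to $I$. They contribute zero on a complete iteration of rank $1$ or $2$, and $O(1)$ on a complete stage. A subroutine for $N$, $P$ or $U$ contributes $O(\mu^6)$ through its nonlinear instructions, since $|x_1|\le K\mu^6$. Outside its inner repetitions of higher rank, an iteration or passage contains $O(\ell^2)$ letters.

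Call an iteration of rank $j\in\{1,2\}$ \emph{normal} if it and its predecessor are complete and each has $\Sigma\le1$. By Step 2 it begins with deviation $O(b_j)$. Then the correcting loops in its check stay in the cores: their tests see values $O(b_j)$, and $U$ produces values $O(s_1)$. Its raw checks only multiply coordinates by bounded factors, and $U$ preserves volume. So $I$ is within $\mu^{E/3}$ of the logarithmic Jacobian of the exact iteration.

The latter is zero in (B3), non-negative in $\Pi$, and at least $-t^2\mu^{59}$ in the prelude. Thus the normal iterations of one repetition lose at most $\mu^4$ in total. At most $3+2\Sigma$ iterations are not normal. Consequently the nonlinear instructions lose at most $\mu^3(1+\Sigma)$ in a repetition of rank $2$. They then lose at most $\mu^2(1+\Sigma)$ in a repetition of rank $1$. Hence $I\ge-C\ell-\Sigma$ on our portion, and $I\ge-O(1)-\Sigma$ on a complete stage.

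If a complete stage has $\Sigma>\log(1/\mu)$, this gives $I\ge-2\Sigma$. Otherwise, by \eqref{chk}, it follows the exact program after its check. On a free path the deviation there is at least $\rho_i$, so $I\ge0$ by \eqref{stage}. With \eqref{jac} we conclude that every portion of a free piece satisfies
\begin{equation}\label{low}
\log J\ge(k-2)\Sigma-C\ell .
\end{equation}
This proves (1).

\textbf{Step 4: payment.}
A piece as in (2) stays in the cores at first. If $v$ were halting, it would halt. If it is not regular, then $p(y)>\log(1/\mu)$ by \eqref{pen}. The piece remains in the cores until the accumulated $p$ reaches $\log(1/\mu)$. By then its Jacobian is at least $\mu^{-k}/2$. By \eqref{low} it is paid.

A piece as in (3) has $\Sigma\le\log(1/\mu)$ by \eqref{low}. By \eqref{chk}, its deviation after the first check is $O(\mu^{19})$. So it computes $\Pi$ accurately, and the accumulated $p$ never reaches $\log(1/\mu)$. By \eqref{pen}, the point $y$ after the check lies in a box. The rest of the piece stays in the cores and ends with $|y'|=O(\mu^{-3})$.
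\end{proof}

\begin{proof}[Proof of Proposition \ref{null}]
The maps are injective, so a path is determined by its edges and its last point. By Lemma \ref{piece}(1), there is $R=\mu^{-C}$ which bounds the sum of $1/J$ over free pieces ending at a given point, the empty piece included. For paid pieces the bound is $R\mu^{k/2}$.

Consider free paths ending at an exit point. Consider also free paths ending at the base whose last piece is not regular, including the empty path. We claim that for each end point the sum of $1/J$ is at most $2R^3$. We use induction on a bound for the length, at all levels simultaneously.

By Lemma \ref{piece}(2), every derived path of such a path ends at an exit point and is followed by a paid piece. By Lemma \ref{piece}(2) and (3), a complete piece which is neither regular nor paid can only be followed by a regular or a paid one. So the path consists of at most two initial pieces, some number of groups, and at most one final piece. A group has the form
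$$(\text{possibly a derived path})\ (\text{a paid piece})\ (\text{possibly one more piece}).$$
Derived paths are shorter, and the charts change their Jacobians by a factor at most $2$. Hence the sum is at most
$$R^3\sum_{j\ge0}\bigl((1+4R^3)R^2\mu^{k/2}\bigr)^j\le2R^3,$$
because $k$ is large compared with $C$. This proves the claim and (1).

Let $X_n$ be the set in (2) at level $n$. By the claim and the change of variables formula, the number of non-regular pieces in the orbit of a point is integrable over $X_n$. So almost every such orbit has a last non-regular piece. This piece ends at some $H_v(y)$ with $y\in X_{n+1}$. The same formula gives
$$\operatorname{Leb}X_n\le2R^3\cdot2\lambda^d\operatorname{Leb}X_{n+1}\le\tfrac12\operatorname{Leb}X_{n+1},$$
since $d>2k$. These measures are bounded uniformly in $n$, so they all vanish.
\end{proof}

\section{Construction of the flows}\label{s6}
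We now fix $\ell$, and first describe the trapped orbits.

\begin{lemma}\label{hist}
There is $c>0$ with the following property. For each trapped orbit and each sheet, there are arbitrarily large $j$ such that the orbit lies in that sheet at all times in $[j,(1+c)j]$. Moreover, the diameters of the images of each ball of a trap tend to zero.
\end{lemma}

\begin{proof}
All trapped orbits eventually follow, up to a shift of sheets, the itinerary of the start ball of level $0$. Let $\mathcal E$ be the set of edges in this itinerary, with sheets disregarded. For even $n$, the itinerary of level $n$ is the same sequence shifted by $n$ sheets, because each prelude makes one switch.

Let $L_n(e)$ be the number of edges of level $0$ represented by $e\in\mathcal E$ at the even level $n$. These are the lengths of the iterates of a substitution, so $L_n(e)\asymp n^{\alpha(e)}\beta(e)^n$ \cite{SS}. Here $\beta(e)\ge\ell$. The macro of a switch contains $O(1)$ switches, and other macros contain none. Hence the fastest growth is attained by an edge $e_*$ which is not a switch.

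The start vertex of level $n$ is reached at a time bounded by a constant multiple of $L_n(e_*)$. The same holds for the first occurrence of $e_*$ at that level. This occurrence lasts $L_n(e_*)$ steps and takes place in the single sheet $n+\text{const}$. As $n$ runs over the even numbers, every sheet occurs infinitely often.

The last assertion follows from the Lipschitz bound in Proposition \ref{ren}, applied at each level.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1: a smooth model.}
For an edge $e$ of $A$, let $\Omega_e$ be the core enlarged by $3h_i$ in each coordinate. Put $F_e=g_e\circ\Pi_e\circ\Gamma_e$ on $\Omega_e$, with $\Pi_e$ and $\Gamma_e$ as follows.

The map $\Pi_e$ is a smooth triangular map which multiplies the two ballast groups by $e^{p_1},e^{p_2}\ge1$. It is defined with bump functions, so that $p=0$ on the core and $p>\log(1/\mu)$ outside the core enlarged by $h_i$. The map $\Gamma_e$ acts on each coordinate separately, with derivative at least $1$. It is the identity on the core enlarged by $2h_i$, and it maps $\Omega_e$ onto $[-\mu^{-3},\mu^{-3}]^d$.

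Let $D_e$ be the set where $p\le\log(1/\mu)$. Then every $C^r$-small perturbation of $F$ belongs to $\mathscr A$, and has Jacobian at least $\mu^{1-k}$ on $\Omega_e\setminus D_e$.

Cut an orbit in $\Omega=\bigcup\Omega_e$ at its steps outside the sets $D_e$. Each of these steps starts at an exit point. By Proposition \ref{null}(1), the sum of $1/J$ over free orbit segments ending with such a step is bounded by $\sum_j\mu^{j(k-C)}$. So almost every infinite free orbit makes finitely many such steps. Together with Proposition \ref{null}(2), this gives:
\begin{itemize}
\item[$(*)$] for every $C^r$-small perturbation of $F$, almost every point whose orbit stays in $\Omega$ is trapped.
\end{itemize}

Place the charts of the vertices far apart in one copy of $\R^d$. Then $F(\partial\Omega)$ is disjoint from $\Omega$. The $F_e$ are orientation-preserving embeddings of disjoint discs. Join the discs by thin tubes to form one disc, and extend $F$ over the tubes as an immersion. Precompose with a shrinking of a large ball $\mathbb B$ onto this disc which is the identity near $\Omega$. This extends $F$ to an immersion $\mathbb B\to\operatorname{int}\mathbb B$. We extend it further to a smooth map from $\R^d$ into a compact subset of $\operatorname{int}\mathbb B$.

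Let $x_*$ be the centre of the start ball. Choose a smooth $\beta:\R^d\to[0,1]$ which is $0$ near $\Omega\cap F^{-1}\Omega$ and $1$ outside a compact subset of $\operatorname{int}\Omega$.

\textbf{Step 2: the flow.}
Put $n_0=2d+3$, and let $\dim M\ge n_0$. Take the linear saddle
$$\dot u=u,\qquad(\dot X,\dot v,\dot Z)=-(X,v,Z),$$
with $u,v\in\R$, $X\in\R^d$ and $Z=(Z',Z'')$, where $Z'\in\R^{d+1}$. On $\{v=1\}$ use the coordinates $(x,\zeta,z)=(X,u+\frac12,Z)$. Our section is given by $x\in\mathbb B$, $|\zeta-\frac12|\le\frac34$, $|z|\le1$. A point of it with $u\ne0$ arrives at $\{u=\pm1\}$ with $(X,v,Z)=|u|(x,1,z)$.

Let $\kappa(v)$ be a cut-off equal to $0$ for $v\le0.1$ and to $1$ for $v\ge0.3$. Define maps into the $(x,\zeta)$-space by
$$\Psi_+=(x_*,0),\qquad \Psi_-=(1-\kappa(v))\,(x_*,1)+\kappa(v)\bigl(F(X/v),\beta(X/v)\bigr).$$
For a large vector $w$ and a small $\epsilon>0$, the maps
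$$(X,v,Z)\mapsto\bigl(\Psi_\pm+\epsilon Z',\ \epsilon((X,v)\pm w),\ \epsilon Z''\bigr)$$
embed the two exit discs disjointly into the section. Adjust their orientations by the sign of one coordinate of $Z'$. As for the geometric Lorenz flow, realize them by two flow tubes in a chart of $M$.

Let $\mathcal K$ be the part of the section where $|\zeta|\le0.1$, or $\zeta\ge0.9$, or $x\notin\operatorname{int}\Omega$. Up to $O(\epsilon)$, points of $\mathcal K$ return as follows:
\begin{itemize}
\item if $\zeta>\frac12$, to $(x_*,0)$;
\item if $\zeta<\frac12$ and $x\notin\operatorname{int}\Omega$, to $\zeta=1$;
\item if $|\zeta|\le0.1$, to $(F(x),\beta(x))$.
\end{itemize}
If $0<\beta(x)<1$, then $F(x)$ is at a definite distance from $\Omega$. So $\mathcal K$ returns into a compact subset of its interior. Its orbits therefore accumulate on an attracting set, which contains the singularity. Take a trapping neighbourhood $V$ of this set with smooth transverse boundary \cite{Co}. We choose it so that every orbit in $V$ reaches $\mathcal K$ or converges to the singularity.

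On $M\setminus\operatorname{int}V$ take a Morse function which is minimal exactly on $\partial V$ and has no interior local minimum \cite{Mi}. Extend the vector field by a negative gradient of this function. Its zeros are hyperbolic and none is a sink. So, for this vector field and all nearby ones, almost every point of $M$ enters $V$ and then returns to $\mathcal K$ forever.

The three rules above persist under perturbation. Near $\zeta=\frac12$ this is because an orbit off the stable manifold follows one of the two separatrices. Hence almost every orbit either returns close to $(x_*,0,0)$, or has $x\in\Omega$ and $|\zeta|\le0.1$ at all its returns to $\mathcal K$.

\textbf{Step 3: reduction to a system.}
Put $r_0=r+1$, and consider a $C^{r_0}$-close vector field. Near $\Omega\cap F^{-1}\Omega$ and for $|\zeta|\le0.1$, its return map is $C^{r+1}$-close to $(x,\zeta,z)\mapsto(F(x),0,0)$. Using a cut-off, extend it to a map $\Phi$ which is close to this one for all $x\in\mathbb B$.

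The map $\Phi$ has a $C^r$ strong stable foliation; compare \cite{HPS}. Indeed, write $D\Phi=\left(\begin{smallmatrix}A_1&A_2\\A_3&A_4\end{smallmatrix}\right)$ with respect to $x$ and $(\zeta,z)$. The slope $L$ of an invariant plane field satisfies
$$L=A_1^{-1}\bigl((L\circ\Phi)(A_3L+A_4)-A_2\bigr).$$
Since $A_2,A_3,A_4$ are $C^r$-small, this is a contraction on the unit ball of $C^r$, and its fixed point is $C^r$-small. The Frobenius tensor of this field is invariant and is strictly contracted by pull-back, so it vanishes.

Projection $\varpi$ along the leaves onto $\{(\zeta,z)=0\}$ semiconjugates $\Phi$ to a $C^r$-small perturbation $\hat F$ of $F$. Points close to $(x_*,0,0)$ project into the start ball. Since $\varpi$ is a submersion, $(*)$ shows that almost every orbit of the second kind in Step 2 also projects to a trapped orbit of $\hat F$. Thus the orbits meeting $\varpi^{-1}$ of a trap, at some level, form an open set of full volume in $M$.

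\textbf{Step 4: historic behaviour.}
Along these orbits the return times are eventually bounded above and below. If the time averages converged, the number of returns to each sheet per unit time would converge. By Lemma \ref{hist}, each sheet is avoided on arbitrarily late intervals $[j,(1+c)j]$. So all three limits would be zero, which is impossible. Hence these orbits are historic.

Finally, let $W$ be the preimage under $\varpi$ of one ball of a trap. Its points have a common itinerary, which is not eventually periodic by Lemma \ref{hist}. So its images under the return map are disjoint, and they do not converge to a periodic orbit. Their diameters tend to zero, by Lemma \ref{hist} and the contraction of the leaves. Therefore $W$ is a contracting non-trivial wandering domain.
\end{proof}

\begin{thebibliography}{KNS}
\bibitem[AG]{AG} M. Andersson and P.-A. Guih\'eneuf, Historic behaviour vs.\ physical measures for irrational flows with multiple stopping points, Adv. Math. 409 (2022).
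\bibitem[Ba]{Ba} P. G. Barrientos, Historic wandering domains near cycles, Nonlinearity 35 (2022).
\bibitem[Be]{Be} P. Berger, Emergence in dynamical systems, arXiv:2609.28264.
\bibitem[BB]{BB} P. Berger and S. Biebler, Emergence of wandering stable components, J. Amer. Math. Soc. 36 (2023).
\bibitem[CL]{CL} D. Coates and S. Luzzatto, Persistent non-statistical dynamics in one-dimensional maps, arXiv:2302.11411.
\bibitem[CV]{CV} E. Colli and E. Vargas, Non-trivial wandering domains and homoclinic bifurcations, Ergodic Theory Dynam. Systems 21 (2001).
\bibitem[Co]{Co} C. Conley, Isolated invariant sets and the Morse index, CBMS 38, Amer. Math. Soc., 1978.
\bibitem[CYZ]{CYZ} S. Crovisier, D. Yang and J. Zhang, Empirical measures of partially hyperbolic attractors, Comm. Math. Phys. 375 (2020).
\bibitem[DRS]{DRS} B. Durand, A. Romashchenko and A. Shen, Fixed-point tile sets and their applications, J. Comput. System Sci. 78 (2012).
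\bibitem[G]{G} P. G\'acs, Reliable cellular automata with self-organization, J. Stat. Phys. 103 (2001).
\bibitem[GW]{GW} J. Guckenheimer and R. F. Williams, Structural stability of Lorenz attractors, Publ. Math. IH\'ES 50 (1979).
\bibitem[HPS]{HPS} M. Hirsch, C. Pugh and M. Shub, Invariant manifolds, Lecture Notes in Math. 583, Springer, 1977.
\bibitem[HK]{HK} F. Hofbauer and G. Keller, Quadratic maps without asymptotic measure, Comm. Math. Phys. 127 (1990).
\bibitem[KV]{KV} K. Khodjasteh and L. Viola, Dynamically error-corrected gates for universal quantum computation, Phys. Rev. Lett. 102 (2009).
\bibitem[KNS]{KNS} S. Kiriki, Y. Nakano and T. Soma, Non-trivial wandering domains for heterodimensional cycles, Nonlinearity 30 (2017).
\bibitem[KS]{KS} S. Kiriki and T. Soma, Takens' last problem and existence of non-trivial wandering domains, Adv. Math. 306 (2017).
\bibitem[LR]{LR} I. Labouriau and A. Rodrigues, On Takens' last problem: tangencies and time averages near heteroclinic networks, Nonlinearity 30 (2017).
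\bibitem[MR]{MR} A. Meyer and D. Ritchie, The complexity of loop programs, Proc. 22nd ACM National Conference, 1967.
\bibitem[Mi]{Mi} J. Milnor, Lectures on the $h$-cobordism theorem, Princeton Univ. Press, 1965.
\bibitem[P]{P} J. Palis, A global view of dynamics and a conjecture on the denseness of finitude of attractors, Ast\'erisque 261 (2000).
\bibitem[R]{R} D. Ruelle, Historical behaviour in smooth dynamical systems, in Global analysis of dynamical systems, Inst. Phys., 2001.
\bibitem[SS]{SS} A. Salomaa and M. Soittola, Automata-theoretic aspects of formal power series, Springer, 1978.
\bibitem[T94]{T94} F. Takens, Heteroclinic attractors: time averages and moduli of topological conjugacy, Bol. Soc. Brasil. Mat. 25 (1994).
\bibitem[T08]{T08} F. Takens, Orbits with historic behaviour, or non-existence of averages, Nonlinearity 21 (2008).
\bibitem[Ta]{Ta} A. Talebi, Non-statistical rational maps, Math. Z. 302 (2022).
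\bibitem[VK]{VK} L. Viola and E. Knill, Robust dynamical decoupling of quantum systems with bounded controls, Phys. Rev. Lett. 90 (2003).
\end{thebibliography}

\end{document}
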